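\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Do}{\mathbf D_0}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\bm}{\boldsymbol m}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
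\title{The optimal stability threshold for two-dimensional\\ compressible Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Couette flow of the 2-D isentropic compressible Navier--Stokes equations on $\T\times\R$ with small viscosity $\mu$. Huang, Li and Xu proved its nonlinear stability under perturbations of size $\mu^{\frac{11}3+}$. Li, Wang and Zhang reached size $\mu$, which formal asymptotics suggested to be sharp. We prove that, for every fixed Mach number, $H^3$ perturbations of size $\delta_0\mu^{5/6}$ generate global solutions whose non-zero modes obey the growth and enhanced dissipation rates of the linearized problem. We also prove that these stability estimates fail for perturbations much larger than $\mu^{5/6}$, so $\frac56$ is their exact threshold.

The non-zero modes are measured by the wave action of sound, for which the main quadratic terms need no commutator estimate. The zero mode is too large to be treated perturbatively, and is controlled by the entropy and the transport of potential vorticity. Above the threshold, we show that the estimates would produce an inviscid Burgers flow that never forms a shock.
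\end{abstract}

\section{Introduction}

We consider the compressible Navier--Stokes equations
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\p_t\rho+\dv(\rho\bu)=0,\qquad (x,y)\in\T\times\R,\ t\ge0,\\
&\p_t(\rho\bu)+\dv(\rho\bu\otimes\bu)+M^{-2}\nabla P(\rho)=\mu\Delta\bu+(\lambda+\mu)\nabla\dv\bu,
\end{aligned}\right.
\end{equation}
where $\T=\R/\mathbb Z$ and $M>0$ is the Mach number. The pressure is smooth on $(0,\infty)$, with $P'>0$ and $P'(1)=1$. The viscosities satisfy $\mu>0$ and $0\le\lambda+\mu\le\Lambda\mu$ for a fixed $\Lambda$. The Couette flow $\rho=1$, $\bu=(y,0)$ is a steady solution.

The transition threshold problem \cite{TTRD,BGM} asks for the smallest $\beta$ such that perturbations of size $\mu^\beta$ are stable. For incompressible flow in Sobolev spaces, the exponent $\frac12$ was obtained in 2-D in \cite{BVW} and lowered to $\frac13$ in \cite{MZ,WZ23}. In 3-D, the exponent $\frac32$ of \cite{BGM} was lowered to $1$ in \cite{WZ21}.

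For compressible flow, Kagei \cite{Kagei} proved stability at small Reynolds and Mach numbers. At high Reynolds number, sound waves are amplified by the shear at the rate $t^{1/2}$ \cite{CRS}. Antonelli, Dolce and Marcati \cite{ADM} proved this for the linearized problem, together with enhanced dissipation at times $t\gtrsim\mu^{-1/3}$; see \cite{ZZZ} for 3-D. The first nonlinear threshold is due to Huang, Li and Xu \cite{HLX}, who treated data of size $\mu^\beta$, $\beta>\frac{11}3$, in $H^5$ under additional integrability assumptions. The best result known to us is that of Li, Wang and Zhang \cite{LWZ}, who obtained $\beta=1$ in $H^4$. The number $\frac56$ occurs in a formal count in \cite[Remark 1.3]{LWZ}, but a commutator is argued there to cost another $\mu^{1/6}$, so that $1$ would be optimal. In 3-D, the exponent $\frac32$ was obtained in \cite{LWXZ}.

In this paper we write
\[
\rho=1+\phi,\qquad \bu=(y,0)+\psi,\qquad \psi=(\psi_1,\psi_2),
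\]
and prove stability with $\beta=\frac56$ in $H^3$. We then show that the resulting estimates hold for no smaller exponent. The precise statements are Theorems \ref{MT} and \ref{OPT}. The exponent has a simple meaning. A sheared sound wave of initial size $\eps$ has amplitude $\eps t^{1/2}$ and wave number $t$, so it breaks at time $\eps^{-2/5}$. Viscosity acts first exactly when $\eps\ll\mu^{5/6}$.

There are two difficulties below the exponent $1$. One is the commutator loss just mentioned. The other is that the $x$-independent part of the solution leaves the perturbative regime, since one-dimensional waves of amplitude $\eps\gg\mu$ steepen before viscosity affects them.

Our strategy is as follows. First, we measure the acoustic part in $H^{-1/2}$, which is the level of the wave action. In this norm the main quadratic terms are in divergence form and are absorbed directly by the dissipation. We use the good unknown and the cross terms of \cite{ADM}, and bounded multipliers of the type used in \cite{BGM,ADM}. Secondly, we prove decay only for $\p_x^2(\phi,\psi)$, allow $(\p_y+t\p_x)^2(\phi,\psi)$ to grow at a much smaller exponential rate, and interpolate. Thirdly, we control the zero mode by exact nonlinear identities, namely the entropy, as in \cite{Kanel}, and the transport of potential vorticity.

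For optimality, we show that the stability estimates would force the rescaled sound waves to converge to an $H^1$ solution of the inviscid Burgers equation on too long a time interval. A formal Burgers description of shearing waves in accretion discs was given by Heinemann and Papaloizou \cite{HP}.

\medskip\noindent\textbf{Notations.}
\begin{itemize}
\item $\Do f=\mathring f$ is the average of $f$ in $x$, and $f_{\neq}=f-\mathring f$. We write $\norm f$ and $\norm f_\infty$ for the $L^2$ and $L^\infty$ norms, and $\langle\cdot,\cdot\rangle$ for the $L^2$ inner product.
\item $\ell=\mu^{1/3}$, $\nu=\lambda+2\mu$, $\jt=(1+t^2)^{1/2}$, and $(f_1,f_2)^\perp=(-f_2,f_1)$.
\item $\cT=\p_t+y\p_x$ and $\Gamma=\p_y+t\p_x$. Both $\p_x$ and $\Gamma$ commute with $\cT$.
\item $\hat f(k,\xi)$ is the unitary Fourier transform and $p=k^2+\xi^2$. We put
$\norm f_{\cH^s}=\norm{(1+k^2+(\xi+kt)^2)^{s/2}\hat f}$. This is the $H^s$ norm in the coordinates $(X,Y)=(x-ty,y)$.
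\item Constants in $\lesssim$ and $\approx$ may depend on $M,P,\Lambda$, but not on $\mu$, $t$ or the size of the data.
\end{itemize}

Section 2 contains the reformulation and the main results. The zero mode is estimated in Section 3, the non-zero modes in Section 4, and the $\Gamma$-derivatives in Section 5. Section 6 proves the optimality.

\section{Reformulation and main results}
\subsection{The perturbation system}

The scaling $(x,y,\bu)\mapsto M(x,y,\bu)$ preserves the Couette flow. It changes the Mach number to $1$, the viscosities to $M^2\mu$ and $M^2\lambda$, and the period to $M$. We make this change once and for all. Non-zero wave numbers then satisfy $|k|\gtrsim1$. Set
\[
d=\dv\psi,\qquad \omega=\p_x\psi_2-\p_y\psi_1,\qquad \cL\psi=\mu\Delta\psi+(\nu-\mu)\nabla d .
\]
The perturbation solves
\begin{equation}\label{per}
\left\{\begin{aligned}
&\cT\phi+d=-\dv(\phi\psi),\\
&\cT\psi+\psi_2\mathbf e_1+\nabla\phi-\cL\psi=-\psi\cdot\nabla\psi-\nabla h(\phi)-g(\phi)\cL\psi,
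\end{aligned}\right.
\end{equation}
where $g(\phi)=\frac{\phi}{1+\phi}$, $h'(\phi)=\frac{P'(1+\phi)}{1+\phi}-1$ and $h(0)=0$. In particular $h(\phi)=O(\phi^2)$.

The low frequencies of $\mathring\psi_1$ may grow because of the lift-up effect, so we separate them:
\[
\psi=b\,\mathbf e_1+u,\qquad b(t,y)=\mathbf 1_{\{|\p_y|\le1\}}\mathring\psi_1,\qquad \cT_b=\cT+b\p_x .
\]
We write $b'=\p_yb$ and $\omega_u=\curl u=\omega+b'$. Following \cite{ADM}, let
\[
w=\omega+\phi-\mu d .
\]
Take the divergence and the curl of the second equation in \eqref{per}, and use
\[
\curl(\psi\cdot\nabla\psi)=\dv(\psi\omega),\qquad
\dv(\psi\cdot\nabla\psi)=b\p_xd+2b'\p_xu_2+\dv(u\cdot\nabla u),
\]
together with $u\cdot\nabla u=\frac12\nabla|u|^2+\omega_uu^\perp$. This gives
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\cT_b\phi+d=-\dv(\phi u),\\
&\cT_bd+2\p_x\psi_2+\Delta\phi-\nu\Delta d=-\Delta\big(\tfrac12|u|^2+h\big)-\dv\big(\omega_uu^\perp+2b'u_{2\neq}\mathbf e_1+g\cL\psi\big),\\
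&\cT_bw-\mu\Delta w+\mu(\nu-\mu)\Delta d-2\mu\p_x\psi_2=\dv H,
\end{aligned}\right.
\end{equation}
where
\[
H=-uw+\mu\big(u\cdot\nabla u-ud+\nabla h+2b'u_{2\neq}\mathbf e_1+g\cL\psi\big)+(g\cL\psi)^\perp .
\]

\subsection{Construction of the energy functionals}

For $Z\in\{\p_x,\Gamma\}$ let $(R,A,W)=Z^2(\phi,d,w)$, and put
\[
U=p^{-1/2}\hat A,\qquad e=|\hat R|^2+|U|^2,\qquad a=|k|^{1/3}p^{-1/2},\qquad \ell_k=\ell|k|^{2/3}.
\]
We introduce the densities
\begin{equation}\label{dens}
\begin{aligned}
\mathsf E&=(a+\ell+\ell^4p)e+|\hat W|^2,\\
\mathsf G&=\ell_k\big((a+\ell)e+|\hat W|^2\big)+\ell^4pe+\ell^3p|\hat W|^2+\ell^7p^2|U|^2 .
\end{aligned}
\end{equation}
The term $ae$ is the wave action. Define
\[
E_Z=\sum_k\int\mathsf E\,d\xi,\qquad G_Z=\sum_k\int\mathsf G\,d\xi,\qquad D_Z=G_Z+\ell E_Z .
\]
We write $E_x,G_x,D_x$ when $Z=\p_x$. For $k\ne0$ we have $a\lesssim1$ and $\ell\mathsf E\lesssim\mathsf G$, so $D_x\approx G_x$.

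Recall that $\omega=w-\phi+\mu d$. Also $|\hat u|\lesssim p^{-1/2}|\hat d|+|\hat\omega|$, because the low frequencies of $\mathring\psi_1$ have been removed. Hence
\begin{align}
\ell^{\frac12}\norm{Z^2(\phi,u,\omega,\omega_u)}+\norm{Z^2w}+\ell^2\norm{Z^2\nabla(\phi,\psi,u)}&\lesssim E_Z^{1/2},\label{cE}\\
\ell\norm{Z^2(\phi,u,\omega,\omega_u)}+\ell^{\frac12}\norm{Z^2w}+\ell^2\norm{Z^2\nabla(\phi,\psi,u)}+\ell^{\frac72}\norm{Z^2\nabla^2\psi}&\lesssim D_Z^{1/2},\label{cD}\\
\norm{|\nabla|^{-\frac12}Z^2(\phi,\psi,\omega)_{\neq}}&\lesssim E_Z^{1/2}.\label{cA}
\end{align}
For the zero mode we write $n=\mathring\phi$, $v=\mathring\psi_2$, and set
\[
E_0=\norm{(n,v)}^2+\norm{\mathring w}_{H^1}^2,\qquad G_0=\mu\big(\norm{(n_y,v_y)}^2+\norm{\mathring w_y}_{H^1}^2\big).
\]

\subsection{Main results}

\begin{Thm}\label{MT}
There are $\mu_0,\delta_0,\kappa,C>0$, depending only on $M,P,\Lambda$, with the following property. If $0<\mu\le\mu_0$ and
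\[
\eps:=\norm{(\phi,\psi)(0)}_{H^3(\T\times\R)}\le\delta_0\,\mu^{5/6},
\]
then \eqref{per} has a unique global solution in $C([0,\infty);H^3)$, and for all $t\ge0$,
\begin{align}
\jt^{-\frac12}\norm{(\phi,\psi,\omega)_{\neq}}_{\cH^{5/4}}+\norm{(\omega+\phi)_{\neq}}_{\cH^{7/4}}&\le C\eps\,e^{-\kappa\mu^{1/3}t},\label{m1}\\
\norm{(\mathring\phi,\mathring\psi_2,\p_y\mathring\psi_1)}+\jt^{-1}\norm{\mathring\psi_1}&\le C\eps,\label{m2}\\
\mu^{\frac16}\norm{(\phi,\psi_2)}_\infty+\mu^{\frac23}\norm{\nabla(\phi,\psi)}_\infty&\le C\eps.\label{m3}
\end{align}
Moreover, the left side of \eqref{m3} tends to zero as $t\to\infty$.
\end{Thm}

The next theorem concerns the quantity
\[
\mathcal Q(t)=\jt^{-\frac12}\big(\norm{(\phi,\psi)_{\neq}}_{\cH^1}+\norm{\omega_{\neq}}\big)+\norm{(\mathring\phi,\mathring\psi_2,\p_y\mathring\psi_1)}+\jt^{-1}\norm{\mathring\psi_1},
\]
which is $O(\eps)$ for all time under \eqref{m1} and \eqref{m2}.

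\begin{Thm}\label{OPT}
Assume $P''(1)\ne-2$, and fix any $\varphi\in H^4(\T\times\R)$ with $\varphi_{\neq}\not\equiv0$. There is $S>0$ such that for every $K>0$ there is $\eta>0$ with the following property. If
\[
\eta^{-1}\mu^{5/6}\le\eps\le\eta,
\]
then no $H^3$ solution of \eqref{per} with data $(\phi,\psi)(0)=(0,\eps\nabla\varphi)$ satisfies
\begin{equation}\label{hyp}
\norm{(\phi,\psi)(t)}_\infty\le\tfrac12\quad\text{and}\quad\mathcal Q(t)\le K\eps\qquad\text{for all }0\le t\le S\eps^{-2/5}.
\end{equation}
\end{Thm}

\begin{Rem}
The condition $P''(1)\neq-2$ is genuine nonlinearity, and it holds for every polytropic gas. For $\eps=\eta^{-1}\mu^{5/6}$ and small $\mu$, the bounds \eqref{m1}--\eqref{m2} imply \eqref{hyp} with $K$ depending only on $C$ and $\varphi$. Hence Theorem \ref{MT} is false if $\frac56$ is replaced by any smaller exponent, even for smooth compactly supported data.

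Optimality is meant in this sense. We do not decide whether larger perturbations remain smooth and eventually return to the Couette flow.
\end{Rem}

\begin{Rem}
The rates in \eqref{m1} are those of the linearized problem \cite{ADM}. In the range $\eps\ll\mu$, \cite{LWZ} also bounds the derivatives of the zero mode by $C\eps$. We make no such claim, and our bounds for these derivatives lose powers of $\mu$; see \eqref{z1}.
\end{Rem}

In the coordinates $(X,Y)$, \eqref{per} is a symmetrizable hyperbolic--parabolic system without the unbounded coefficient $y$. The classical local theory (cf.\ \cite{MN}) therefore gives the following.

\begin{Thm}[Local existence]\label{LET}
For data in $H^3$ with $\inf(1+\phi)>0$, \eqref{per} has a unique local solution $(\phi,\psi)\in C_tH^3$ with $\psi\in L^2_tH^4$. It extends as long as its $H^3$ norm stays bounded and the density stays bounded below.
\end{Thm}

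This regularity suffices for the computations below. The energy identity for the transport of $\nabla Z^2\phi$ is justified, as usual, by Friedrichs' commutator lemma.

Let $\kappa>0$ be the constant fixed in \eqref{kappa}, which depends only on the linear system. Define
\begin{align*}
\mathcal N(T)={}&\sup_{0\le t\le T}\Big(e^{24\kappa\ell t}E_x+(e^{-\kappa\ell t}+\ell^3)E_\Gamma+E_0\Big)\\
&+\int_0^T\Big(e^{24\kappa\ell t}D_x+(e^{-\kappa\ell t}+\ell^3)D_\Gamma+G_0\Big)dt .
\end{align*}
Clearly $\mathcal N(0)\lesssim\eps^2$. Our a priori assumption is
\begin{equation}\label{aps}
\mathcal N(T)\le\eps_*^2,\qquad \delta_*:=\eps_*\ell^{-5/2}\ll1,\qquad \mu\ll1 .
\end{equation}

\begin{Prop}[A priori estimates]\label{ape}
Under \eqref{aps},
\[
\mathcal N(T)\le C_1\big(\eps^2+(\delta_*+\ell^2)\eps_*^2\big),
\]
where $C_1$ depends only on $M,P,\Lambda$. If $T=\infty$, then also $E_\Gamma(t)\to0$.
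\end{Prop}

\subsection{Consequences of the a priori assumption}

We use the elementary inequalities
\begin{equation}\label{sob}
\begin{gathered}
\norm f_{L^\infty_yL^2_x}^2\lesssim\norm f\min\{\norm{\p_yf},\norm{\Gamma f}\},\qquad
\norm{f_{\neq}}_\infty^2\lesssim\norm{\p_xf}\norm{\p_x\p_yf},\\
\norm{\nabla f}\lesssim\jt\norm f_{\cH^1},\qquad
\norm{\Do(f_1f_2)}_{H^1}\lesssim\norm{f_1}_{\cH^1}\norm{f_2}_{\cH^1}.
\end{gathered}
\end{equation}
The last one follows from the first and the identity $\p_y\Do=\Do\Gamma$. Put
\[
\norm f_*=\norm{f_{\neq}}_{\cH^{7/4}}+\norm{\p_xf}_{\cH^1}.
\]
By Sobolev embedding and interpolation,
\begin{equation}\label{int}
\norm{f_{\neq}}_\infty\lesssim\norm f_*\lesssim\norm{\p_x^2f}^{\frac18}\big(\norm{\p_x^2f}+\norm{\Gamma^2f}\big)^{\frac78}.
\end{equation}

\begin{Lem}\label{cons}
Assume \eqref{aps}. On $[0,T]$ the non-zero modes satisfy
\begin{equation}\label{n1}
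\ell^{\frac12}\norm{(\phi,u,\omega)}_*+\norm w_*+\ell^2\norm{\nabla(\phi,\psi)}_*\lesssim\eps_*e^{-\kappa\ell t},\qquad
\int_0^T\norm{\nabla^2\psi}_*^2dt\lesssim\ell^{-7}\eps_*^2 .
\end{equation}
Moreover,
\begin{gather}
\sum_{j=0}^2\ell^j\norm{\p_y^j(n,v)}+\norm{\mathring\omega}+\norm{\mathring u_1}_{H^1}+\norm{b'}_{H^3}+\mu\norm{\nabla^2\psi}\lesssim\eps_*,\label{z1}\\
\int_0^T\big(\norm{\p_y^2(n,\mathring\psi)}^2+\ell^2\norm{\p_y^3\mathring\psi}^2\big)dt\lesssim\ell^{-5}\eps_*^2,\label{z2}
\end{gather}
and
\begin{equation}\label{pt}
\begin{gathered}
\norm{(\phi,u,\omega_u)}_\infty\lesssim\delta_*\ell^2,\qquad \norm w_\infty\lesssim\delta_*\ell^{\frac52},\qquad
\norm{\Gamma(\phi,u)}_\infty\lesssim\delta_*\ell,\\
\norm{\nabla(\phi,\psi,u)}_\infty\lesssim\delta_*\ell^{\frac12},\qquad
\norm{\nabla^2\phi}+\norm{\p_x\nabla^2\phi}\lesssim\delta_*\ell^{-\frac12},\qquad
\ell^2\!\int_0^T\!\norm{\nabla^2\psi}_\infty^2dt\lesssim\delta_*^2 .
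\end{gathered}
\end{equation}
\end{Lem}

\begin{proof}
Since $\frac{24}8-\frac78>2$, \eqref{n1} follows from \eqref{int}, \eqref{cE}, \eqref{cD} and H\"older's inequality in time.

On the zero mode $\Gamma=\p_y$. Hence $\norm{\p_y^2(n,v)}\lesssim\ell^{-1/2}E_\Gamma^{1/2}\le\ell^{-2}\eps_*$. Interpolation with $E_0$ bounds the first term of \eqref{z1}. The next three terms are then controlled through
\[
-\p_y\mathring\psi_1=\mathring\omega=\mathring w-n+\mu v_y .
\]
This identity also gives $\norm{\p_y^2\mathring\psi}\lesssim\ell^{-2}\eps_*$. In addition $\norm{\nabla^2\psi_{\neq}}\lesssim\jt\norm{\nabla\psi}_*\lesssim\ell^{-3}\eps_*$, which completes \eqref{z1}.

The bound \eqref{z2} follows from \eqref{cD}, $\int D_\Gamma\le\ell^{-3}\eps_*^2$, $\int G_0\le\eps_*^2$ and the same identity.

In \eqref{pt}, the zero modes are estimated by $\norm f_\infty^2\lesssim\norm f\norm{f_y}$ together with $E_0\le\eps_*^2$, \eqref{z1} and \eqref{z2}. For the non-zero modes we use \eqref{n1} and
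\[
\norm{\Gamma f_{\neq}}_\infty^2\lesssim\norm f_*\norm{\nabla f}_*,\qquad
\norm{\p_x\nabla^2\phi}\lesssim\jt\norm{\nabla\phi}_*\lesssim\ell^{-3}\eps_* .\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{MT}]
Take $\eps_*^2=4C_1\eps^2$, with $C_1$ so large that $\mathcal N(0)\le C_1\eps^2$. If $\delta_0$ and $\mu_0$ are small, Proposition \ref{ape} improves \eqref{aps} to $\mathcal N(T)\le\frac12\eps_*^2$. By continuity, \eqref{aps} holds throughout the interval of existence.

Lemma \ref{cons} gives \eqref{m3}, and \eqref{m2} except for $\mathring\psi_1$. For the latter,
\[
\p_t\mathring\psi_1=-v-\Do(u\cdot\nabla\psi_1)+\Do\big((1-g)(\cL\psi)_1\big).
\]
The right side is $O(\eps)$ in $L^2$, because $\norm u\norm{\nabla\psi}_\infty\lesssim\ell^{-1/2}\eps\cdot\ell^{1/2}$.

By \eqref{cA} and \eqref{int},
\[
\norm{(\phi,\psi,\omega)_{\neq}}_{\cH^{5/4}}\lesssim\jt^{\frac12}\norm{|\nabla|^{-\frac12}(\phi,\psi,\omega)_{\neq}}_{\cH^{7/4}}\lesssim\eps\jt^{\frac12}e^{-\kappa\ell t}.
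\]
Together with $\omega+\phi=w+\mu d$ and \eqref{n1}, this gives \eqref{m1}.

Since $\norm{\nabla^3f}\lesssim\jt^2(\norm{\p_x^2\nabla f}+\norm{\Gamma^2\nabla f})$, the $H^3$ norm is bounded on bounded time intervals. The solution is therefore global by Theorem \ref{LET}. Finally, $E_\Gamma\to0$ implies $\norm{\p_y^2(n,v,\mathring\omega)}\to0$. Interpolation with \eqref{m2}, combined with \eqref{n1}, proves the last assertion.
\end{proof}

In Sections 3--5 we assume \eqref{aps} and prove Proposition \ref{ape}.

\section{Estimates on zero mode}

Let $\bar\rho=1+n$. Averaging \eqref{per} and the last equation of \eqref{sys}, we obtain
\begin{equation}\label{zero}
\left\{\begin{aligned}
&n_t+(\bar\rho v)_y=f_1,\\
&v_t+vv_y+(1+h'(n))n_y-\nu\bar\rho^{-1}v_{yy}=f_2,\\
&\mathring w_t+(v\mathring w)_y-\mu\mathring w_{yy}=\p_yf_3,
\end{aligned}\right.
\end{equation}
where
\begin{align*}
f_1&=-\p_y\Do(\phi_{\neq}u_{2\neq}),\\
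f_2&=-\Do\big[u_{1\neq}\p_xu_2+u_{2\neq}\Gamma u_{2\neq}+(h'(\phi)-h'(n))\Gamma\phi+(g(\phi)-g(n))(\cL\psi)_2\big],\\
f_3&=-\mu(\nu-\mu)v_{yy}+\Do\big[-u_{2\neq}w_{\neq}+2\mu u_{1\neq}\p_xu_2+\mu\Gamma h(\phi)+g(\phi)\big((\cL\psi)_1+\mu(\cL\psi)_2\big)\big].
\end{align*}

\subsection{Estimates on the source terms}

\begin{Lem}\label{src}
We have
\[
\norm{(f_1,f_2)}\lesssim\delta_*\eps_*\ell\,e^{-\kappa\ell t},\qquad
\mu^{-1}\int_0^T\norm{f_3}_{H^1}^2dt\lesssim(\delta_*^2+\ell^2)\eps_*^2 .
\]
\end{Lem}

\begin{proof}
Writing $\p_y\Do=\Do\Gamma$ in $f_1$ and using Lemma \ref{cons}, we get
\[
\norm{(f_1,f_2)}\lesssim\norm{(\phi,u)}_*\big(\norm{(\phi,u)}_*+\norm{n_y}+\mu\norm{\nabla^2\psi}\big)\lesssim\ell^{-\frac32}\eps_*^2e^{-\kappa\ell t}.
\]
This is the first bound.

The first four terms of $f_3$ are bounded in $H^1$, respectively, by constant multiples of
\[
\mu^2\norm{v_{yy}}_{H^1},\qquad \norm u_*\norm w_*,\qquad \mu\norm u_*^2,\qquad \mu\norm\phi_\infty\big(\norm{\Gamma\phi}+\norm{\Gamma^2\phi}\big).
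\]
By Lemma \ref{cons} and \eqref{cD}, their contributions to $\mu^{-1}\int\norm{f_3}_{H^1}^2$ are at most of order
\[
\ell^2\eps_*^2,\qquad \ell^{-5}\eps_*^4=\delta_*^2\eps_*^2,\qquad \eps_*^4,\qquad \delta_*^2\ell^2\eps_*^2 .
\]
For the last term of $f_3$, split $g=g(\phi)$ into its zero and non-zero modes. We have $\norm{g_{\neq}}_{\cH^1}\lesssim\norm\phi_*$, because
\[
\Gamma(g(\phi)-g(n))=g'(\phi)\Gamma\phi_{\neq}+(g'(\phi)-g'(n))n_y .
\]
Thus \eqref{sob} and \eqref{pt} give
\[
\norm{\Do(g\nabla^2\psi)}_{H^1}\lesssim\delta_*\ell^2\norm{\p_y^3\mathring\psi}+\delta_*\ell\norm{\p_y^2\mathring\psi}+\norm\phi_*\norm{\nabla^2\psi}_* .
\]
By \eqref{n1} and \eqref{z2}, $\mu\int_0^T\norm{\Do(g\nabla^2\psi)}_{H^1}^2dt\lesssim\delta_*^2\eps_*^2$.
\end{proof}

\subsection{Energy estimates}

\begin{Lem}\label{Zero}
We have $\displaystyle\sup_{[0,T]}E_0+\int_0^TG_0\,dt\lesssim\eps^2+(\delta_*+\ell^2)\eps_*^2$.
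\end{Lem}

\begin{proof}
\textbf{Estimate on $(n,v)$.} Let $\Phi'(n)=n+h(n)$ and $\Phi(0)=0$. The first two equations of \eqref{zero} give the exact identities
\begin{align*}
\frac d{dt}\int\big(\tfrac12\bar\rho v^2+\Phi(n)\big)+\nu\norm{v_y}^2&=\int\big(\tfrac12v^2+\Phi'(n)\big)f_1+\bar\rho vf_2,\\
\frac d{dt}\int vn_y+\int\Phi''(n)n_y^2&=\int\bar\rho v_y^2+\big(\nu\bar\rho^{-1}v_{yy}+f_2\big)n_y-v_yf_1 .
\end{align*}
By Lemma \ref{src}, the first one yields
\[
\norm{(n,v)}^2+\mu\int_0^t\norm{v_y}^2\lesssim\eps^2+\delta_*\eps_*^2 .
\]
The second one, with \eqref{z1} and \eqref{z2}, then yields
\begin{align*}
\mu\int_0^T\norm{n_y}^2&\lesssim\mu\sup_{[0,T]}\norm v\norm{n_y}+\mu\int_0^T\big(\norm{v_y}^2+\mu^2\norm{v_{yy}}^2+\norm{(f_1,f_2)}^2\big)\\
&\lesssim\eps^2+(\delta_*+\ell^2)\eps_*^2 .
\end{align*}

\textbf{Estimate on $\mathring w$.} We have no bound on $\int\norm{v_y}_\infty dt$, so we use quantities whose evolution does not contain $v_y$. The function $q=\mathring w/\bar\rho$ satisfies
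\[
\bar\rho(q_t+vq_y)=\mathcal J:=\mu(\bar\rho q)_{yy}+\p_yf_3-qf_1 .
\]
Using the first equation of \eqref{zero}, we find
\begin{align*}
\frac d{dt}\int\bar\rho q^2&=\int f_1q^2+2q\mathcal J,\\
\frac d{dt}\int\bar\rho^{-1}q_y^2&=-\int\bar\rho^{-2}f_1q_y^2+2\bar\rho^{-1}(\bar\rho^{-1}q_y)_y\mathcal J .
\end{align*}
Let $\mathcal X=\int(\bar\rho q^2+\bar\rho^{-1}q_y^2)\approx\norm q_{H^1}^2$. Integrate $q\mathcal J$ by parts once, and expand $(\bar\rho q)_{yy}$ in the second identity. The error terms are estimated by
\begin{gather*}
\norm{n_yq}^2+\norm{n_yq_y}^2+\norm{n_{yy}q}^2\lesssim\norm{n_y}_{H^1}^2\mathcal X,\\
\norm{qf_1}^2\lesssim\norm{f_1}^2\mathcal X,\qquad \int|f_1|q_y^2\lesssim\norm{f_1}\mathcal X^{\frac12}\norm{q_y}_{H^1}.
\end{gather*}
Young's inequality gives
\[
\mathcal X'+c\mu\norm{q_y}_{H^1}^2\lesssim\mu^{-1}\norm{f_3}_{H^1}^2+\big(\mu\norm{n_y}_{H^1}^2+\norm{f_1}+\mu^{-1}\norm{f_1}^2\big)\mathcal X .
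\]
The coefficient of $\mathcal X$ has time integral $O(1)$, by \eqref{aps}, \eqref{z2} and Lemma \ref{src}. Gr\"onwall's inequality gives
\[
\mathcal X+\mu\int_0^t\norm{q_y}_{H^1}^2\lesssim\eps^2+(\delta_*^2+\ell^2)\eps_*^2 .
\]
The same bound holds for $\mathring w=\bar\rho q$, since $\norm{n_y}+\mu\int_0^T\norm{n_y}_{H^1}^2\lesssim1$.
\end{proof}

\section{Estimates on non-zero modes}

\subsection{Fourier multipliers and the linear estimate}

Applying $Z^2$ to \eqref{sys} leads to a system of the form
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\cT_bR+A=\dv\cF_1,\\
&\cT_bA+2\p_x\Psi_2+\Delta R-\nu\Delta A=\Delta\cF_2+\dv\cF_3,\\
&\cT_bW-\mu\Delta W+\mu(\nu-\mu)\Delta A-2\mu\p_x\Psi_2=\dv\cF_4,
\end{aligned}\right.
\end{equation}
where $\p_x\Psi_2=\p_x\Delta^{-1}(\p_yA+\p_x\Omega)$ and $\Omega=W-R+\mu A$. The next estimate includes the mode $k=0$, which is needed in Section 5. We omit the subscript $Z$.

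\begin{Prop}\label{Lin}
For small $\mu$ there are $c_0\approx1$ and a quadratic functional $\tilde E\approx E$ such that
\begin{align*}
\frac d{dt}\tilde E+c_0G\le{}&C\ell^{-1}\norm{b'}D+\tfrac14\ell^4\langle\nabla\dv\cF_1,\nabla R\rangle\\
&+CD^{\frac12}\Big(\ell^{-1}\norm{(\cF_1,\cF_2)}+\ell^{\frac12}\norm{\nabla\cF_2}+\ell^{-\frac12}\norm{\cF_3}+\ell^{-\frac32}\norm{\cF_4}\Big).
\end{align*}
\end{Prop}

\begin{proof}
We drop the hats. A dot denotes the derivative along the characteristics $\dot\xi=-k$. Put
\[
\varrho=\frac{k^2}p,\qquad \sigma=\frac{\dot p}{2p}=-\frac{k\xi}p,\qquad r=\operatorname{Re}(R\bar U).
\]
Then $|\sigma|\le\min\{\frac12,\varrho^{1/2}\}$ and $\dot\sigma=\varrho-2\sigma^2$. In Steps 1--3 we take $b=0$ and $\cF_i=0$, so that
\begin{align*}
\dot R&=-\sqrt p\,U,\qquad \dot U=\sqrt p\,R+(\sigma-\nu p)U-2\varrho p^{-\frac12}\Omega,\\
\dot W&=-\mu pW+\mu(\nu-\mu)p^{\frac32}U+2\mu(\varrho\Omega-\sigma\sqrt p\,U),
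\end{align*}
with $\Omega=W-R+\mu\sqrt p\,U$. In particular,
\begin{align*}
\dot e&=2(\sigma-\nu p)|U|^2+O(\varrho p^{-\frac12}|\Omega|\sqrt e),\\
\dot r&=\sqrt p\,(|R|^2-|U|^2)+(\sigma-\nu p)r+O(\varrho p^{-\frac12}|\Omega|\sqrt e).
\end{align*}

\textbf{Step 1. The wave action.} Let $s=\sigma(1+p)^{-1/2}$ and
\[
I=a(e+sr)+|W|^2 .
\]
Since $|sr|\le e/4$, we have $\frac34ae+|W|^2\le I\le\frac54ae+|W|^2$. As $\dot a=-\sigma a$,
\begin{equation}\label{action}
\begin{aligned}
\frac d{dt}\big[a(e+sr)\big]={}&a\Big[(s\sqrt p-\sigma)(|R|^2-|U|^2)-2\nu p|U|^2+(\dot s-\nu ps)r\Big]\\
&+O(a\varrho p^{-\frac12}|\Omega|\sqrt e).
\end{aligned}
\end{equation}
For $k\ne0$ we have $|s\sqrt p-\sigma|+|\dot s|\lesssim\varrho$ and $\nu p|sr|\le\nu p|U|^2+\nu\varrho|R|^2$. Hence \eqref{action} is at most $C\varrho I$. For $k=0$ it vanishes.

Next, $|\varrho\Omega-\sigma\sqrt p\,U|\lesssim|k||U|+\varrho(|W|+|R|)$. Applying Young's inequality in the equation for $W$, we arrive at
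\begin{equation}\label{I}
\dot I+\mu p|W|^2\le C\big(\varrho I+\mu\varrho e+\mu^3p^2|U|^2\big).
\end{equation}

\textbf{Step 2. Dissipation of the density.} Let
\[
J=(1+\tfrac18\mu p)e-\mu\sqrt p\,r\approx(1+\mu p)e .
\]
Then
\begin{align*}
\dot J={}&-\mu p|R|^2-(2\nu-\mu)p|U|^2-\tfrac14\mu\nu p^2|U|^2+\tfrac14\mu p\sigma(e+|U|^2)+2\sigma|U|^2\\
&-\mu\sqrt p\,(2\sigma-\nu p)r+O\big((p^{-\frac12}+\mu\sqrt p)\varrho|\Omega|\sqrt e\big).
\end{align*}
Since $\nu\ge\mu$, the first line is at most $-\frac34\mu pe-\frac14\mu^2p^2|U|^2+2\varrho^{1/2}e$. For the second line we use
\begin{gather*}
2\mu\sqrt p\,|\sigma r|\le\tfrac1{16}\mu pe+C\mu\varrho e,\qquad
\mu\nu p^{\frac32}|r|\le\tfrac18\mu^2p^2|U|^2+2\nu^2pe,\\
p^{-\frac12}\varrho|\Omega|\sqrt e\lesssim\varrho I+\mu\varrho e,\qquad
C\mu\sqrt p\,\varrho|\Omega|\sqrt e\le\big(\tfrac1{16}+C\mu\big)\mu pe+C'\mu\varrho(|W|^2+e).
\end{gather*}
For small $\mu$ this gives
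\begin{equation}\label{J}
\dot J+\tfrac12\mu pe+\tfrac18\mu^2p^2|U|^2\le2\varrho^{\frac12}e+C(\varrho I+\mu\varrho e).
\end{equation}

\textbf{Step 3. Enhanced dissipation.} For $k\ne0$ put $\tau=-\xi/k$, $\tilde\ell_k=\min\{\ell_k,3\}$, and
\[
\chi=\exp\Big\{C_2\big(\tfrac\pi2-\arctan\tau\big)+\tfrac\pi2-\arctan(\tilde\ell_k\tau)\Big\},\qquad
-\frac{\dot\chi}\chi=C_2\varrho+\frac{\tilde\ell_k}{1+\tilde\ell_k^2\tau^2}.
\]
For $k=0$ put $\chi=1$. Define
\[
\tilde{\mathsf E}=80\chi I+\ell J\approx\mathsf E,\qquad \tilde E=\sum_k\int\tilde{\mathsf E}\,d\xi .
\]
Choose $C_2$ large enough to absorb the terms $\varrho I$ in \eqref{I} and \eqref{J}, and then take $\mu$ small. Since $\ell\varrho^{1/2}=\ell_ka$, we get
\[
\dot{\tilde{\mathsf E}}+\frac{80\tilde\ell_k}{1+\tilde\ell_k^2\tau^2}I+\mu p|W|^2+\tfrac12\ell^4pe+\tfrac1{16}\ell^7p^2|U|^2\le3\ell_kae,
\]
where the fraction is omitted for $k=0$. There are two cases.
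\begin{itemize}
\item If $\ell\sqrt p\ge3|k|^{1/3}$, then $\ell_ka\le\ell^4p/27$ and $\ell_k\le\mu p/9$.
\item If $\ell\sqrt p<3|k|^{1/3}$, then $\tilde\ell_k=\ell_k$, $\ell_k|\tau|<3$ and $a>\ell/3$. The second term on the left is then at least $8\ell_kI\ge6\ell_kae+8\ell_k|W|^2$.
\end{itemize}
In both cases $\dot{\tilde{\mathsf E}}+c_0\mathsf G\le0$.

\textbf{Step 4. The transport by $b$.} Write $\tilde{\mathsf E}=\sum\mathcal M_{ij}V_i\bar V_j$ with $V=(R,A,W)$. The explicit formulas show that, for $k\ne0$ and $|\xi-\xi'|\le1$,
\[
|k\p_\xi\mathcal M_{ij}|\lesssim(\mathcal M_{ii}\mathcal M_{jj})^{\frac12},\qquad \mathcal M_{ii}(k,\xi)\approx\mathcal M_{ii}(k,\xi').
\]
The operator $b\p_x$ is skew-adjoint, and $\hat b$ is supported in $[-1,1]$. Its contribution is therefore
\[
|\langle[\mathcal M,b]\p_xV,V\rangle|\lesssim\norm{\xi\hat b}_{L^1}E\lesssim\ell^{-1}\norm{b'}D .
\]

\textbf{Step 5. The forcing.} The part $\frac18\ell^4p|R|^2$ of $\tilde{\mathsf E}$ produces $\frac14\ell^4\langle\nabla\dv\cF_1,\nabla R\rangle$. All other contributions are bounded by a constant times
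\begin{multline*}
(a+\ell)\sqrt e\,\big(\sqrt p\,|(\cF_1,\cF_2)|+|\cF_3|\big)+\sqrt p\,|W||\cF_4|\\
+\ell^4\big(\sqrt p\,|R|+p|U|\big)\big(|\cF_1|+\sqrt p\,|\cF_2|+|\cF_3|\big).
\end{multline*}
By \eqref{dens},
\begin{gather*}
(a+\ell)\sqrt{pe}=(|k|^{\frac13}+\ell\sqrt p)\sqrt e\lesssim\ell^{-1}\mathsf G^{\frac12},\qquad
(a+\ell)\sqrt e\lesssim\mathsf E^{\frac12},\\
\sqrt p\,|W|\le\ell^{-\frac32}\mathsf G^{\frac12},\qquad
\ell^4\big(\sqrt p\,|R|+p|U|\big)\lesssim\ell^{\frac12}\mathsf G^{\frac12}.
\end{gather*}
The Cauchy--Schwarz inequality and $E\le\ell^{-1}D$ finish the proof.
\end{proof}

Since $G_x\approx D_x\gtrsim\ell\tilde E_x$, we can now fix $\kappa\approx1$ such that
\begin{equation}\label{kappa}
c_0G_x\ge24\kappa\ell\tilde E_x+2\kappa D_x .
\end{equation}

\subsection{Estimates on the nonlinear terms}

Let $\cC f=[Z^2,b]f_{\neq}$. Thus $\cC=0$ if $Z=\p_x$, and $\cC f=2b'\Gamma f_{\neq}+b''f_{\neq}$ if $Z=\Gamma$. The forcing terms in \eqref{lin} are
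\begin{align*}
\cF_1&=-Z^2(\phi u)-\cC\phi\,\mathbf e_1,&
\cF_2&=-Z^2\big(\tfrac12|u|^2+h\big),\\
\cF_3&=-Z^2\big(\omega_uu^\perp+2b'u_{2\neq}\mathbf e_1+g\cL\psi\big)-\cC d\,\mathbf e_1,&
\cF_4&=Z^2H-\cC w\,\mathbf e_1 .
\end{align*}
Put $\mathbb D_Z=D_x$ if $Z=\p_x$, and $\mathbb D_Z=D_x+D_\Gamma$ if $Z=\Gamma$. Also put
\[
\Theta(t)=\delta_*^{-1}\ell^2\norm{\nabla^2\psi}_\infty^2,\qquad\text{so that}\qquad\int_0^T\Theta\,dt\lesssim\delta_*
\]
by \eqref{pt}.

\begin{Lem}\label{NL}
For $Z\in\{\p_x,\Gamma\}$,
\[
\frac d{dt}\tilde E_Z+c_0G_Z\lesssim\delta_*\mathbb D_Z+\Theta E_Z+\ell^2\norm{Zu\cdot\nabla\nabla Z\phi}\,D_Z^{\frac12}.
\]
\end{Lem}

\begin{proof}
At a fixed time $Z$ is a constant vector field, so $\norm{Zf}_{L^4}^2\le3\norm f_\infty\norm{Z^2f}$ by integration by parts. Consequently
\begin{gather*}
\norm{Z^2(f_1f_2)}\lesssim\norm{f_1}_\infty\norm{Z^2f_2}+\norm{f_2}_\infty\norm{Z^2f_1},\\
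\norm{Z^2g(\phi)}+\norm{Z^2h'(\phi)}\lesssim\norm{Z^2\phi},\qquad \norm{Z^2h(\phi)}\lesssim\norm\phi_\infty\norm{Z^2\phi}.
\end{gather*}
Combining these with \eqref{cE}, \eqref{cD} and \eqref{pt}, we get
\begin{align*}
\norm{Z^2(\phi u,|u|^2,h,\omega_uu)}&\lesssim\delta_*\ell^2\cdot\ell^{-1}D_Z^{\frac12},\\
\norm{Z^2(u\otimes\nabla u,\nabla h)}&\lesssim\delta_*\big(\ell^2\cdot\ell^{-2}+\ell^{\frac12}\cdot\ell^{-1}\big)D_Z^{\frac12},\\
\norm{Z^2(uw)}&\lesssim\delta_*\big(\ell^2\cdot\ell^{-\frac12}+\ell^{\frac52}\cdot\ell^{-1}\big)D_Z^{\frac12},\\
\norm{Z^2(\nabla(\phi,u)\otimes\nabla\phi)}&\lesssim\delta_*\ell^{\frac12}\cdot\ell^{-2}D_Z^{\frac12},\\
\norm{Z^2(g\nabla^2\psi,\phi\nabla d)}&\lesssim\delta_*\ell^2\cdot\ell^{-\frac72}D_Z^{\frac12}+\ell^{-\frac12}\norm{\nabla^2\psi}_\infty E_Z^{\frac12}.
\end{align*}
The terms containing $b$ involve only non-zero modes of the other factor. We have $\norm{b'}_{W^{2,\infty}}\lesssim\eps_*$ and $\norm{f_{\neq}}_{\cH^2}\lesssim\norm{\p_x^2f}+\norm{\Gamma^2f}$. Hence
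\[
\ell\norm{\big(\cC\phi,Z^2(b'u_{2\neq})\big)}+\ell^{\frac12}\norm{\cC w}+\ell^2\norm{(\cC d,\nabla\p_x\cC\phi)}\lesssim\eps_*\mathbb D_Z^{\frac12}.
\]
Recalling that $\mu=\ell^3$ and $\eps_*=\delta_*\ell^{5/2}$, we conclude that
\begin{multline}\label{F}
\ell^{-1}\norm{(\cF_1,\cF_2)}+\ell^{\frac12}\norm{\nabla\cF_2}+\ell^{-\frac12}\norm{\cF_3}+\ell^{-\frac32}\norm{\cF_4}\\
\lesssim\delta_*\mathbb D_Z^{\frac12}+\ell\norm{\nabla^2\psi}_\infty E_Z^{\frac12}.
\end{multline}

It remains to treat the highest derivative of the density. We have
\[
-\nabla\dv\cF_1=u\cdot\nabla\nabla R+Q_1+Q_2+2Zu\cdot\nabla\nabla Z\phi,
\]
where
\[
Q_1=Z^2\Big(\sum_j\nabla u_j\,\p_j\phi+d\nabla\phi+\phi\nabla d\Big)+\nabla\p_x\cC\phi,\qquad Q_2=Z^2u\cdot\nabla\nabla\phi .
\]
Integration by parts gives $\ell^4|\langle u\cdot\nabla\nabla R,\nabla R\rangle|\lesssim\norm d_\infty D_Z$. Any other term $Q$ contributes at most $\ell^2\norm QD_Z^{1/2}$.

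The estimates above bound $\ell^2\norm{Q_1}$ by the right side of \eqref{F}. By \eqref{sob}, \eqref{cD} and \eqref{pt},
\[
\ell^2\norm{Q_2}\le\ell^2\norm{Z^2u}_{L^\infty_yL^2_x}\norm{\nabla^2\phi}_{L^2_yL^\infty_x}\lesssim\ell^2\cdot\ell^{-\frac32}D_Z^{\frac12}\cdot\delta_*\ell^{-\frac12}=\delta_*D_Z^{\frac12}.
\]
The lemma now follows from Proposition \ref{Lin}, the bound $\ell^{-1}\norm{b'}\lesssim\delta_*$, and Young's inequality.
\end{proof}

\subsection{Enhanced dissipation for non-zero modes}

\begin{Lem}\label{ED}
We have $\displaystyle\sup_{[0,T]}e^{24\kappa\ell t}E_x+\int_0^Te^{24\kappa\ell t}D_x\,dt\lesssim\eps^2$.
\end{Lem}

\begin{proof}
Take $Z=\p_x$. By \eqref{sob} and \eqref{cD}, $\norm{\p_xu}_\infty\lesssim\ell^{-3/2}D_x^{1/2}$. Hence \eqref{pt} gives
\[
\ell^2\norm{\p_xu\cdot\nabla\nabla\p_x\phi}\lesssim\delta_*D_x^{\frac12}.
\]
For small $\delta_*$, Lemma \ref{NL} and \eqref{kappa} yield
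\[
\frac d{dt}\tilde E_x+24\kappa\ell\tilde E_x+\kappa D_x\le C\Theta\tilde E_x .
\]
Gr\"onwall's inequality concludes the proof.
\end{proof}

\section{Estimates on higher-order derivatives}

We now take $Z=\Gamma$. Since $\Gamma^2$ does not annihilate the zero mode, $G_\Gamma$ alone does not control $\ell E_\Gamma$.

\begin{Lem}\label{HO}
We have
\begin{align*}
\sup_{[0,T]}e^{-\kappa\ell t}E_\Gamma+\int_0^Te^{-\kappa\ell t}D_\Gamma\,dt&\lesssim\eps^2,\\
\sup_{[0,T]}E_\Gamma+\int_0^TD_\Gamma\,dt&\lesssim\eps^2+\ell^{-3}\int_0^TG_0\,dt .
\end{align*}
If $T=\infty$, then $E_\Gamma(t)\to0$.
\end{Lem}

\begin{proof}
Write $\p_y=\Gamma-t\p_x$ and use $\norm{\p_x\Gamma f}^2\le\norm{\p_x^2f}\norm{\Gamma^2f}$. By \eqref{pt} and \eqref{cD},
\begin{align*}
\ell^2\norm{\Gamma u\cdot\nabla\nabla\Gamma\phi}&\lesssim\delta_*\ell^3\big(\norm{\Gamma^2\nabla\phi}+\jt\norm{\p_x\Gamma\nabla\phi}\big)\\
&\lesssim\delta_*\big(D_\Gamma^{\frac12}+\langle\ell t\rangle(D_xD_\Gamma)^{\frac14}\big).
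\end{align*}
For small $\delta_*$, Lemma \ref{NL} therefore gives
\begin{equation}\label{Gam}
\frac d{dt}\tilde E_\Gamma+\frac{c_0}2G_\Gamma\le C\delta_*\ell E_\Gamma+C\Theta\tilde E_\Gamma+C\langle\ell t\rangle^4D_x .
\end{equation}
By Lemma \ref{ED}, $\int_0^T\langle\ell t\rangle^4D_x\,dt\lesssim\eps^2$. For small $\delta_*$ we also have $C\delta_*E_\Gamma\le\frac\kappa2\tilde E_\Gamma$. Multiplying \eqref{Gam} by $e^{-\kappa\ell t}$ and using Gr\"onwall's inequality, we get the first estimate.

For the second estimate we claim that
\[
\ell E_\Gamma\lesssim G_\Gamma+\ell^{-3}G_0 .
\]
For $k\ne0$ this is the inequality $\ell\mathsf E\lesssim\mathsf G$. For $k=0$ we have $e=\xi^4(|\hat n|^2+|\hat v|^2)$ and $W=\mathring w_{yy}$. The claim then follows from $\ell^2\xi^4\le\ell^4\xi^6+\xi^2$ and $\ell\norm{\mathring w_{yy}}^2\le\ell^{-2}G_0$. Inserting it into \eqref{Gam}, we obtain
\[
\frac d{dt}\tilde E_\Gamma+cD_\Gamma\lesssim\ell^{-3}G_0+\Theta\tilde E_\Gamma+\langle\ell t\rangle^4D_x,
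\]
and the second estimate follows.

If $T=\infty$, then $\tilde E_\Gamma$ is integrable, and its derivative is bounded above by an integrable function. Hence it tends to zero.
\end{proof}

Lemmas \ref{Zero}, \ref{ED} and \ref{HO} prove Proposition \ref{ape}, and with it Theorem \ref{MT}.

\section{Optimality of the threshold}

We prove Theorem \ref{OPT}. Suppose that, for some $S$ and $K$, \eqref{hyp} holds along a sequence of parameters with
\[
\eps\to0,\qquad \mu\eps^{-6/5}\to0 .
\]
We will show that $S$ is bounded by a constant depending only on $\varphi$, $M$ and $P$. Any larger $S$ then has the stated property.

Put $T_\eps=\eps^{-2/5}$. In this section all functions and Sobolev norms are taken in the coordinates $(X,Y)$, and constants may depend on $S$, $K$ and $\varphi$.

\subsection{The equation for the profiles}

Introduce the orthonormal frame $\mathbf T=(t,1)/\jt$, $\mathbf N=(-1,t)/\jt$. Subscripts $T$ and $N$ denote components and derivatives in this frame. Then
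\[
\cT=\p_t,\qquad \p_T=\jt^{-1}\p_Y,\qquad \p_N=-\jt\p_X+t\jt^{-1}\p_Y,\qquad \dot{\mathbf N}=\jt^{-2}\mathbf T .
\]
The momentum $\bm=\rho\psi$ satisfies
\begin{equation}\label{mom}
\cT\phi+\dv\bm=0,\qquad \cT\bm+m_2\mathbf e_1+\nabla\phi=-\dv\Sigma+\cL\psi,
\end{equation}
where $\Sigma=\rho\psi\otimes\psi+\big(P(1+\phi)-P(1)-\phi\big)\mathrm{Id}$. Hence $z_\pm=(\phi\pm m_N)_{\neq}$ solve
\begin{equation}\label{zpm}
\begin{aligned}
(\p_t\pm\p_N)z_\pm={}&\frac t{2\jt^2}(z_\pm-z_\mp)\\
&+\Big(\mp\p_N\Sigma_{NN}-\p_Tm_T\pm\frac{2m_T}{\jt^2}\mp\p_T\Sigma_{NT}\pm(\cL\psi)_N\Big)_{\neq}.
\end{aligned}
\end{equation}

Let $\mathcal U=(\phi,\psi)$. By \eqref{hyp}, $\mathcal U_{\neq}$ is $O(\eps\jt^{1/2})$ in $L^\infty_YL^2_X$ and in every $L^q$, $2\le q<\infty$. Moreover,
\[
\norm{\mathring\psi_1}_\infty\lesssim\eps\jt^{\frac12},\qquad \norm{(\mathring\phi,\mathring\psi_2,\mathring\psi_N)}\lesssim\eps .
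\]
Comparing each nonlinear expression with its value at $\mathring{\mathcal U}$, we get
\begin{gather*}
\norm{(\bm-\psi)_{\neq}}+\norm{\Sigma_{\neq}}\lesssim\norm{\,|\mathcal U_{\neq}|(|\mathcal U_{\neq}|+|\mathring{\mathcal U}|)\,}\lesssim\eps^2\jt,\\
\norm{\big(\Sigma_{NN}-\psi_{N\neq}^2-\tfrac12P''(1)\phi_{\neq}^2\big)_{\neq}}\lesssim\eps^2\jt^{\frac12}+\eps^3\jt^{\frac32}.
\end{gather*}
The identity $\omega=\p_T\psi_N-\p_N\psi_T$ reads
\[
\jt\p_X\psi_T=\omega-\jt^{-1}\p_Y\psi_N+t\jt^{-1}\p_Y\psi_T .
\]
It follows that
\begin{equation}\label{tang}
\norm{\psi_{T\neq}}\lesssim\eps\jt^{-\frac12}.
\end{equation}
Finally, $\norm{\cL\psi_{\neq}}_{H^{-1}}\lesssim\mu\jt^2\norm{\psi_{\neq}}_{H^1}$.

Define the curve $\gamma$ by $\gamma(0)=0$ and $\dot\gamma=(-\jt,t\jt^{-1})$. The profiles are
\begin{align*}
V_\pm(t,\cdot)&=\eps^{-1}\jt^{-\frac12}z_\pm(t,\cdot\pm\gamma(t)),\\
\tilde V_\pm(t,\cdot)&=\eps^{-1}\jt^{-\frac12}(\phi\pm\psi_N)_{\neq}(t,\cdot\pm\gamma(t)).
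\end{align*}
They satisfy $\norm{\tilde V_\pm}_{H^1}\lesssim1$ and $\norm{V_\pm-\tilde V_\pm}\lesssim\eps^{4/5}$. Write $V_\mp^\sharp=V_\mp(t,\cdot\pm2\gamma(t))$, and similarly for $\tilde V_\mp^\sharp$. Set
\[
\alpha=\frac{P''(1)+2}8\neq0,\qquad \alpha'=\frac{P''(1)-2}4 .
\]
The preceding bounds turn \eqref{zpm} into
\begin{equation}\label{prof}
\begin{aligned}
\p_tV_\pm={}&-\frac t{2\jt^2}V_\mp^\sharp\pm\eps\jt^{\frac32}\p_X\Big(\alpha\tilde V_\pm^2+\alpha(\tilde V_\mp^\sharp)^2+\alpha'\tilde V_\pm\tilde V_\mp^\sharp\Big)\\
&+O_{H^{-1}}\big(\jt^{-2}+\eps\jt+\mu\jt^2\big).
\end{aligned}
\end{equation}
The integral of $\eps\jt+\mu\jt^2$ over $[0,ST_\eps]$ is $O(\eps^{1/5}+\mu\eps^{-6/5})=o(1)$.

By \eqref{prof}, $\norm{\p_tV_\pm}_{H^{-1}}\lesssim1$. Differentiating the definition of $V_\mp^\sharp$ therefore gives
\[
\p_XV_\mp^\sharp=\mp\frac1{2\jt}\p_tV_\mp^\sharp+O_{H^{-1}}(\jt^{-1}).
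\]
We invert $\p_X$ on the non-zero modes and integrate by parts in time. For $t_1\le t_2\le ST_\eps$ this yields
\begin{equation}\label{osc}
\Big\|\int_{t_1}^{t_2}\frac t{\jt^2}V_\mp^\sharp\,dt\Big\|_{H^{-1}}\lesssim\langle t_1\rangle^{-1}.
\end{equation}
Consequently
\begin{equation}\label{equi}
\norm{V_\pm(t_2)-V_\pm(t_1)}_{H^{-1}}\lesssim\langle t_1\rangle^{-1}+\eps\langle t_2\rangle^{\frac32}(t_2-t_1)+o(1).
\end{equation}

\subsection{The linear flow}

Let $(\phi^L,\psi^L)$ solve the inviscid linearized system with data $(0,\nabla\varphi)$. Let $V_\pm^L$ be its profiles, defined as above with $\eps=1$ and $\bm=\psi^L$.

For this solution $\omega^L+\phi^L\equiv0$. We apply \eqref{action} to the undifferentiated solution, with $\mu=\nu=0$ and $W=0$. It gives $|\dot I|\lesssim\varrho I$. Since $\int\varrho\,dt\le\pi$ along each characteristic,
\begin{equation}\label{adia}
p(t)^{-\frac12}e(t)\approx p(0)^{-\frac12}e(0),\qquad k\neq0 .
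\end{equation}
Hence $\norm{(\phi^L,\psi^L)_{\neq}}_{H^1}+\norm{\omega^L_{\neq}}\lesssim\jt^{1/2}$. The argument of the previous subsection now applies for all $t\geq0$, without the nonlinear and viscous terms. It gives
\[
\norm{V^L_\pm(t_2)-V_\pm^L(t_1)}_{H^{-1}}\lesssim\langle t_1\rangle^{-1}.
\]
Thus $V^L_\pm(t)$ converges, in $H^{-1}$ and by interpolation in $L^2$, to some $V_\pm^\infty\in H^1$.

By \eqref{tang}, \eqref{adia}, the limit $\sqrt p/\jt\to|k|$, and Fatou's lemma,
\[
\norm{V^\infty_+}^2+\norm{V^\infty_-}^2=2\lim_{t\to\infty}\jt^{-1}\norm{(\phi^L,\psi^L)_{\neq}}^2\gtrsim\sum_{k\ne0}\int|k|\,p(0)^{-\frac12}e(0)\,d\xi>0 .
\]
We may assume that $V_+^\infty\ne0$, the other case being identical. Note that $V_+^\infty$ depends only on $\varphi$ and $M$.

On a fixed time interval, \eqref{mom} shows that $\eps^{-1}(\phi,\bm)_{\neq}$ solves the inviscid linearized system with a source of size $O(\eps+\mu)$ in $H^{-1}$. The linear flow is a Fourier multiplier bounded by $e^t$. Hence
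\begin{equation}\label{fixed}
V_\pm(t)\to V^L_\pm(t)\quad\text{in }H^{-1},\qquad\text{for each fixed }t .
\end{equation}

\subsection{Passage to the limit}

Put $t=T_\eps s$ and fix $s_0>0$. Interpolating \eqref{equi} with the $H^1$ bound, we get
\begin{equation}\label{eq2}
\norm{\tilde V_\pm(T_\eps s)-\tilde V_\pm(T_\eps s')}^2\lesssim|s-s'|+o(1),\qquad s_0\le s,s'\le S .
\end{equation}
By the Rellich and Arzel\`a--Ascoli theorems, a subsequence of $\tilde V_+(T_\eps s)$ converges in $L^2_{\rm loc}$, locally uniformly for $s\in(0,S]$. Its limit $V$ belongs to $L^\infty(0,S;H^1)$ and has zero mean in $X$.

In \eqref{equi} take $t_2=T_\eps s$. Pass to the limit along the subsequence using \eqref{fixed}, and then let $t_1\to\infty$. This gives $\norm{V(s)-V_+^\infty}_{H^{-1}}\lesssim s^{5/2}$. Therefore $V\in C([0,S];L^2)$ and $V(0)=V^\infty_+$.

We next show that the other family disappears: for each $L>0$,
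\begin{equation}\label{sep}
\int_{s_0}^S\norm{\tilde V_-^\sharp(T_\eps s)}_{L^2(|Y|\le L)}^2\,ds\to0 .
\end{equation}
Split $[s_0,S]$ into intervals of length at most $\theta$. On each of them freeze the profile $\tilde V_-$ at the left endpoint, while keeping the translation by $2\gamma(T_\eps s)$. By \eqref{eq2}, the total error is $O(\theta)+o(1)$.

The $Y$-component of $\gamma(T_\eps s)$ moves with speed comparable to $T_\eps$. By Fubini's theorem, each frozen profile contributes $O(L/T_\eps)$. Thus the upper limit in \eqref{sep} is $O(\theta)$, and $\theta>0$ is arbitrary.

Since $\eps T_\eps^{5/2}=1$, the equations \eqref{prof}, \eqref{osc} and \eqref{sep} give $\p_sV=\alpha s^{3/2}\p_X(V^2)$ in the sense of distributions. In the time variable $\varsigma=\frac25s^{5/2}$, this is
\begin{equation}\label{Burg}
\p_\varsigma V=\alpha\p_X(V^2),\qquad 0<\varsigma<\tfrac25S^{\frac52},\qquad V(0)=V^\infty_+ .
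\end{equation}

\subsection{Proof of Theorem \ref{OPT}}

We use an interaction functional of the kind found in \cite{GP}. Since $V\in L^\infty H^1$, we have $V\in L^\infty L^q$ for $2\le q<\infty$, and $\p_\varsigma V\in L^\infty(L^1\cap L^{3/2})$. The chain rule therefore applies to \eqref{Burg} and gives
\[
\p_\varsigma(V^2)=\tfrac43\alpha\,\p_X(V^3).
\]
In particular,
\[
\mathsf m(Y):=\Do(V^2)=\Do\big((V_+^\infty)^2\big)
\]
is independent of time. It belongs to $L^1\cap L^\infty$ and is not identically zero.

Let $B=\p_X^{-1}V$ be the primitive of $V$ with zero mean. Then $\p_\varsigma B=\alpha(V^2-\mathsf m)$, and so
\[
\frac d{d\varsigma}\iint BV^2\,dXdY=-\alpha\iint\big(\tfrac13V^4+\mathsf m^2\big)\,dXdY .
\]
On the other hand $|B|\le M\mathsf m^{1/2}$, which gives $|\iint BV^2|\le M^2\int\mathsf m^{3/2}dY$ at all times. Integrating in $\varsigma$, we conclude that
\[
S^{\frac52}\le\frac{5M\int\mathsf m^{3/2}\,dY}{|\alpha|\int\mathsf m^2\,dY}.
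\]
The right side depends only on $\varphi$, $M$ and $P$. This proves Theorem \ref{OPT}. \qed

\end{document}
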